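# The local signature theorem on Cheeger spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local index theorem for the signature operator on stratified pseudomanifolds of arbitrary depth, with the ideal boundary conditions given by any self-dual mezzoperversity. No Witt condition and no spectral gap on the links are assumed. The signature and the homology $L$-class are sums over the strata of Hirzebruch forms multiplied by explicit eta forms of the links. The same method shows that Cheeger's combinatorial $L$-cycles converge to the Chern–Weil forms when piecewise flat spaces approximate a smooth manifold. This is the analogue for Pontryagin classes of the theorem of Cheeger, Müller and Schrader.

## Introduction

This paper gives a Chern–Weil formula for the signature of a singular space, and shows that the formula is compatible with polyhedral approximation.

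Cheeger's Hodge theory on spaces with conical singularities led him to two formulas [Ch]. With isolated cone points, the signature is the integral of the $L$-form, corrected by the eta invariants of the links. On a piecewise flat space the integral disappears, and the eta invariants of the links form a cycle representing the $L$-class.

Albin, Leichtnam, Mazzeo and Piazza [ALMP2] extended the Hodge theory to all smoothly stratified pseudomanifolds. Over a stratum with even-dimensional link, the middle cohomology of the links is a flat bundle with an intersection form. A *self-dual mezzoperversity* $\mathcal W$ chooses in each of these bundles, in order of increasing depth, a flat subbundle equal to its own annihilator. A space that admits such a choice is a *Cheeger space*. It has a Fredholm signature operator, whose index is its signature. We compute this index locally.

Rigid metrics and controlled forms are recalled in §1. We write $\tau$ for the signature grading and $L(g)$ for the Hirzebruch form. For a connection with curvature $F$ we put $\operatorname{ch}_2(E)=\operatorname{tr}e^{iF/\pi}$.

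**Theorem 1.** *Let $(\hat X,\mathcal W)$ be a compact oriented Cheeger space of even dimension with a rigid metric $g$. Let $D$ be its signature operator, twisted by a Hermitian bundle $E$ with a controlled connection. For every controlled function $f$,*
$$\lim_{t\to0}\operatorname{Tr}\big(\tau f e^{-tD^2}\big)=\sum_Y\int_Y f\,L(g_Y)\wedge\eta_Y\wedge\operatorname{ch}_2(E).$$
*The sum is over all strata, and $\eta_Y=1$ on the regular part. On a singular stratum, $\eta_Y$ is given by formula (4.1). It depends only on the bundle of links, with its fibre metrics, connection and mezzoperversity, and it commutes with pull-back of this bundle. Each integrand is smooth on the resolution of $Y$. In particular,*
$$\operatorname{sign}(\hat X)=\int_{\hat X^{\rm reg}}L(g)+\sum_{Y\ \rm singular}\int_Y L(g_Y)\wedge\eta_Y .$$
*The current $\sum_Y[Y]\wedge L(g_Y)\wedge\eta_Y$ is closed and represents the homology $L$-class.*

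For the second result, let $(M^n,g)$ be a closed oriented Riemannian manifold and fix $C_0>1$. An *$\varepsilon$-approximation* is a triangulation $K$ of $M$ with a piecewise flat metric $g_K$ such that:

- each $n$-simplex has diameter at most $\varepsilon$ and volume at least $\varepsilon^n/C_0$;
- $|g_K-g|_g\le C_0\varepsilon^2$;
- the inclusion of each flat simplex in $M$ is smooth, with second derivatives bounded by $C_0$.

For example, a uniformly fat triangulation by Riemannian barycentric simplices [DVW], with geodesic edge lengths, is of this kind. If $\sigma$ has codimension $4k$, let $C(\sigma)$ be its normal cone and set
$$\mathsf c(\sigma)=\lim_{t\to0}\operatorname{Tr}\big(\tau\chi e^{-t\Delta_{C(\sigma)}}\big),$$
where $\chi$ is a cutoff equal to one near the vertex. This is Cheeger's coefficient, which he identified, up to the sign convention, with the eta invariant of the link [Ch].

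**Theorem 2.** *Let $1\le k\le n/4$. There is a constant $C=C(M,g,C_0)$ such that, for small $\varepsilon$, every $\varepsilon$-approximation and every smooth $(n-4k)$-form $\alpha$ satisfy*
$$\Big|\sum_{\dim\sigma=n-4k}\mathsf c(\sigma)\int_\sigma\alpha-\int_M L_k(g)\wedge\alpha\Big|\le C\varepsilon\|\alpha\|_{C^2}.$$
*Moreover $|\mathsf c(\sigma)|\le C\varepsilon^{4k}$.*

There are two difficulties. The first is that the domain of $d+\delta$ changes with the metric, so the operator at a stratum is not a perturbation of its model on a fixed domain. We use instead that the domain of $d$ does not change. It follows that the supertrace is a smooth function of the metric in the $L^\infty$ topology.

The second difficulty is to find the cancellations that make the limit exist. We obtain them at positive time, by applying invariant theory to the Taylor coefficients of that smooth function. This uses only the Euclidean directions along a stratum, so it does not matter how singular the link is.

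For smooth links, signature formulas of this type go back to [APS, Ch] and to Bismut and Cheeger [BC1, BC2]. Spaces with one singular stratum were studied further by Brüning [Br], Cheeger and Dai [CD], and Atiyah and LeBrun [AL]. The closest earlier result is the index formula of Albin and Gell-Redman [AG]. It treats general Dirac operators in arbitrary depth, under a spectral gap hypothesis on the links. That hypothesis excludes the harmonic forms on which Cheeger's boundary conditions are imposed. Theorem 1 removes it for twisted signature operators; we do not treat other Dirac operators. The $L$-class in the non-Witt case is due to Banagl [Ba]; see also [ALMP3]. Alexander–Spanier representatives, which are not concentrated on the diagonal, are constructed for manifolds in [CST] and for Witt spaces in [MW].

Cheeger, Müller and Schrader [CMS] proved the convergence of the Lipschitz–Killing curvatures, which are elementary functions of the angles. We know of no earlier proof for the Pontryagin forms, where the coefficients are spectral invariants.

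Several of our tools are borrowed. Signature operators of measurable metrics come from Teleman [Te], and their regular dependence on the metric is close to results of Axelsson, Keith and McIntosh [AKM]. We also use finite propagation speed [CGT], the invariant theory of Gilkey and Atiyah–Bott–Patodi [Gi, ABP], a simple form of the singular asymptotics lemma [BS], and Getzler's filtration [Ge].

## 1. Bounded metrics on Cheeger spaces

In this section we fix the geometric setting and study the supertrace as a function of the metric.

### 1.1. Rigid metrics

We use the smoothly stratified spaces and resolutions of [ALMP1]. Each point of a stratum $Y$ of dimension $h$ has a distinguished neighborhood $\mathbb B^h\times C(Z)$, with coordinates $(y,x,z)$. Here $x$ is the radial variable on the cone. The regular part counts as a stratum of depth zero, whose cone is a point.

A form is *controlled* if near every point of every stratum it is pulled back from $\mathbb B^h$. A connection is controlled if it has controlled local connection forms. Controlled partitions of unity exist, and controlled forms compute $H^*(\hat X;\mathbb R)$ [Ve].

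It is convenient to define rigidity for families, by induction on the depth.

**Definition 1.1.** Let $P$ be a manifold. A *rigid family* on $P\times\hat X$ is a nonnegative symmetric two-tensor on $P\times\hat X^{\rm reg}$ which, near each point of each stratum $P\times Y$, has the form
$$\kappa_0+\rho^2(dx^2+x^2\kappa).$$
Here $\kappa_0$ is a smooth tensor on $P\times\mathbb B^h$ of rank $h$, positive along $\mathbb B^h$. The function $\rho>0$ is smooth on $P\times\mathbb B^h$. The tensor $\kappa$ is a rigid family on $(P\times\mathbb B^h)\times Z$. When $P$ is a point we speak of a *rigid metric*.

Thus a rigid metric is locally
$$g=g_Y+\rho(y)^2(dx^2+x^2\kappa),\qquad \kappa=g_Z(y)\big(dz+A_\alpha(y)\,dy^\alpha\big),\tag{1.1}$$
and $\kappa$ records the metrics on the links together with a connection. These are the iterated exactly conic metrics of [ALMP1, ALMP2]. The factor $\rho$ is present because near a deeper stratum the whole cone is scaled by the deeper radial variable. A family of rigid metrics is *smooth* if all these local data are smooth in the parameters, on locally uniform neighborhoods.

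### 1.2. The de Rham complex

Let $(\hat X,\mathcal W)$ be a compact oriented Cheeger space of even dimension $n$. Put $c(\xi)=\xi\wedge-\iota_\xi$ and $\tau=i^{n/2}c(e^1)\cdots c(e^n)$. The following facts are proved in [ALMP2, §§4–6], for rigid metrics whose links are suitably scaled.

**(a)** The mezzoperversity determines a closed extension $d$ of the exterior derivative, with $d^2=0$, whose domain is independent of the metric. The domain is defined by local conditions. It is preserved by multiplication by controlled functions, and by diffeomorphisms of resolutions that respect the boundary fibrations and the mezzoperversities.

**(b)** The adjoint of $d$ is $\delta=-\tau d\tau$. The operator $d+\delta$ has compact resolvent, and its $\tau$-graded index is the signature.

**(c)** The domain of $d+\delta$ lies in $x_{\rm tot}^{1/4}L^2$, where $x_{\rm tot}$ is a total boundary defining function.

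We also need one consequence of the definition of the boundary conditions.

**(d)** If $N$ is a closed manifold, the complex of $N\times\hat X$ is the tensor product of the complexes of the factors.

Indeed, let $v$ be smooth on $N$ and let $u\in\operatorname{Dom}(d+\delta)$. The Cauchy data of $v\otimes u$ are those of $u$ tensored with $v$, so $v\otimes u$ satisfies the boundary conditions. These forms span a core for the tensor product operator. Hence the two self-adjoint operators agree.

### 1.3. The supertrace

A *bounded metric* is a measurable metric uniformly equivalent to a rigid one. We use the same domain for $d$ for all bounded metrics, so no scaling condition is needed from now on. The formula for $\delta$ in (b) says that this domain is its own annihilator under $\int d(u\wedge v)$. It therefore holds for every bounded metric.

For a bounded measurable one-form $a$ with skew-Hermitian matrix values, let
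$$D=d+\delta_g+c_g(a)\quad\text{on }\operatorname{Dom}d\cap\operatorname{Dom}\delta_g .$$
This operator is self-adjoint and anticommutes with $\tau$. Nontrivial bundles are included as direct summands of trivial ones.

**Lemma 1.2.** *For a Schwartz function $\varphi$, the map $(g,a)\mapsto\varphi(D)$ is smooth from $L^\infty$ to the trace class. Each derivative is bounded by a Schwartz seminorm of $\varphi$, uniformly when $g$, $g^{-1}$ and $a$ are bounded. As a multilinear function of the perturbations, each derivative is continuous under bounded almost everywhere convergence.*

*Proof.* The operator $S=(1+\delta d)^{-1}$ sends $w$ to the solution $u\in\operatorname{Dom}d$ of
$$\langle du,dv\rangle_g+\langle u,v\rangle_g=\langle w,v\rangle_g\qquad(v\in\operatorname{Dom}d).$$
This is a coercive problem on a fixed Hilbert space, so $S$ and $dS$ are smooth in $g$ in operator norm. With $\Delta=(d+\delta)^2$, the Hodge decomposition gives
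$$(1+\Delta)^{-1}=S+\tau S\tau-1,\qquad (d+\delta)(1+\Delta)^{-1}=dS-\tau\,dS\,\tau .$$
So the resolvents of $d+\delta$ at $\pm i$ are smooth. The same holds for its bounded perturbation $D$. Write $\mathcal R=(D-i)^{-1}$.

Next we show that $\mathcal R$ lies in a Schatten class. First take a suitably scaled metric and $a=0$. Let $u$ lie in the spectral subspace $|D|\le\lambda$, where $\lambda\ge1$. By (c) and the closed graph theorem, $\|x_{\rm tot}^{-1/4}u\|\le C\lambda\|u\|$. So half of $\|u\|^2$ is carried by a set $\{x_{\rm tot}\ge c\lambda^{-4}\}$. The ball about $p$ whose radius is a small multiple of $x_{\rm tot}(p)$ has bounded geometry after rescaling. Interior elliptic estimates therefore give $|u|\le C\lambda^{N_0}\|u\|$ on this set, for some $N_0$. Integrating over it the sum of squares of an orthonormal basis bounds the dimension of the subspace by $C\lambda^{2N_0}$.

The nonzero eigenvalues of $\delta d$ are the min-max values of $\|du\|^2/\operatorname{dist}(u,\ker d)^2$, and $d\delta$ has the same ones. They change by bounded factors with $g$, and the kernel of $\Delta$ keeps its dimension. Adding $c(a)$ moves eigenvalues by a bounded amount. Thus $\mathcal R$ is uniformly bounded in a fixed Schatten class $\mathcal S_p$.

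Any Schwartz function of $D$ is a Fourier series, with rapidly decreasing coefficients, in the unitary $U=(D+i)(D-i)^{-1}$. The derivatives of $U^m$ grow polynomially in $m$, which gives smoothness in operator norm. Now write $\varphi(D)=\mathcal R^N\varphi_N(D)$ with $\varphi_N$ Schwartz. Each term in a derivative of order $m$ retains $N-m$ factors $\mathcal R$. Taking $N$ large bounds every derivative in trace norm, and Taylor's formula gives smoothness in that norm.

Finally, these terms are products of fixed operators and of multiplications by the perturbations. Bounded almost everywhere convergence gives strong convergence of the multiplications and their adjoints. The Schatten factors turn this into convergence in trace norm. ∎

Unless we say otherwise, $\varphi$ is even, $\varphi(0)=1$ and $\hat\varphi\in C_c^\infty$. For a bounded function $f$ put
$$\mu_t(g,a;f)=\operatorname{Tr}\big(\tau f\varphi(tD)\big).$$
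We regard $\mu_t$ as a measure. It is invariant under gauge transformations and orientation-preserving isomorphisms, and it changes sign with the orientation. Also $\mu_t(g,a;f)=\mu_1(t^{-2}g,a;f)$. Its total mass is the index, which by Lemma 1.2 is independent of $(g,a)$.

Since $[D,f]=c(df)$ for controlled $f$, the usual energy estimate gives finite propagation speed. So $\mu_t(f)$ depends only on the data within distance $O(t)$ of the support of $f$. In particular it is defined on $\mathbb R^h\times C(Z)$ for compactly supported $f$. One embeds a large bounded region in the product of a torus with the suspension of $Z$, and extends the data in any way.

**Lemma 1.3.** *Suppose $\operatorname{Tr}(\tau f\varphi(tD))$ converges as $t\to0$ for every even $\varphi$ with $\hat\varphi\in C_c^\infty$. Then it converges for every even Schwartz function, and the limit is a fixed multiple of $\varphi(0)$.*

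*Proof.* By the Banach–Steinhaus theorem, the limit is an even distribution acting on $\hat\varphi$. It is unchanged when $\varphi$ is dilated. So it is homogeneous of degree zero, and hence constant.

A dyadic partition of the Fourier transform writes any even Schwartz function as $\sum_{m\ge0}\varphi_m(2^m\,\cdot)$. The $\hat\varphi_m$ are supported in $[-2,2]$ and tend to zero in $C^\infty$ faster than any power of $2^{-m}$. The traces at time $t$ are equicontinuous on such functions. This follows from Banach–Steinhaus for $t\le1$, and from the eigenvalue bound for $t\ge1$. We may therefore take the limit term by term. ∎

## 2. The model family at a stratum

Work in a distinguished neighborhood where (1.1) holds and $a$ is pulled back from $\mathbb B^h$. Define
$$\Phi_{y_0,r}(y,x,z)=(y_0+ry,\,rx,\,z),\qquad g^r=r^{-2}\Phi_{y_0,r}^*g,\qquad a^r=\Phi_{y_0,r}^*a .$$
Explicitly,
$$g^r=g_{\alpha\beta}(y_0+ry)\,dy^\alpha dy^\beta+\rho(y_0+ry)^2(dx^2+x^2\kappa^r),$$
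where $\kappa^r$ is the pull-back of $\kappa$ by $y\mapsto y_0+ry$. This is a smooth family of rigid metrics down to $r=0$. By Lemma 1.2, for $\theta\in C_c^\infty(\mathbb R^h\times[0,\infty))$ the function
$$M(y_0,r;\theta)=\mu_1(g^r,a^r;\theta)=\mu_r(g,a;\theta\circ\Phi_{y_0,r}^{-1})$$
is smooth in $(y_0,r)$ down to $r=0$.

Let $A^\flat=g_Z(A_\alpha,\cdot)\,dy^\alpha$. We view $dg_Z$, $A^\flat$ and $dA^\flat$ as forms in $y$ with values in bounded tensors on $Z$. A *wedge polynomial* in these forms is obtained by wedging them, applying a multilinear functional to their values, and taking finite sums. It makes sense over any parameter manifold and commutes with pull-back.

**Proposition 2.1.** *Let $\chi(x)=\int\theta(y,x)\,dy$. Then*
$$M(y_0,r;\theta)=r^h\,m(y_0;\chi)+O(r^{h+1}),\qquad m\;dy^1\cdots dy^h=\sum_I P_I\wedge\Theta_I .$$
*The $P_I$ are the monomials in the Pontryagin forms of $g_Y$ and the real components of $F$. Each $\Theta_I$ is a wedge polynomial in $dg_Z$, $A^\flat$ and $dA^\flat$. Its coefficients depend only on $h$, $\operatorname{rank}E$, $\varphi$, $\mathcal W$, $g_Z(y_0)$ and the function $\chi(\cdot/\rho(y_0))$.*

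*Proof.* Suppose the Taylor coefficients of $M$ in $r$ of order less than $N$ vanish, for all $y_0$ and $\theta$. We study the coefficient of order $N$. We have
$$M\big(y_0,r;\theta(\cdot-v,\cdot)\big)=M(y_0+rv,r;\theta).$$
So this coefficient is invariant under translations of $\theta$ in $y$, and depends only on $\chi$. We may also change the coordinates $(y,x)$. After rescaling, such a change replaces $\theta$ by a linear transform of $\theta$ plus $r$ times a smooth family of test functions, and the latter does not affect the leading coefficient.

Take normal coordinates for $g_Y$ and the radial gauge for $a$, centered at $y_0$. Put $X=\rho x$, so that
$$g=g_Y+(dX-X\,d\log\rho)^2+X^2\kappa .$$
Then substitute $y+\frac12X^2\nabla\log\rho(y)$ for $y$. This is allowed by (a), and it cancels the cross term $-2X\,dX\,d\log\rho$. In the frame $dy,\,dX,\,X\,dz$, modulo coefficients divisible by $X^2$,
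$$g\equiv g_Y+dX^2+g_Z(y)(X\,dz)+2X\,A^\flat_\alpha(y)(X\,dz)\,dy^\alpha.\tag{2.1}$$
Choose $\theta$ radial in $y$.

The coefficient of $r^N$ is a sum of multilinear expressions in the Taylor coefficients of $g$ and $a$, of total weight $N$. A term $y^\nu X^p$ has weight $|\nu|+p$ in the metric, and weight $|\nu|+p+1$ in the connection. These expressions transform under $O(h)$ by the determinant. By Weyl's theorem, their $\mathbb R^h$-indices are contracted in pairs, except for $h$ indices that are contracted with one alternating tensor.

A Taylor coefficient is symmetric in its $y$-indices and in its $dy$-indices. So it can give at most one index of each kind to the alternating tensor. In our coordinates this number never exceeds its weight. The only possible exceptions are the terms of the metric with $|\nu|=1$, $p=0$ that contain $dy$, and these vanish by (2.1). Hence the coefficient of $r^N$ is zero if $N<h$.

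If $N=h$, every factor must supply exactly its weight in alternating indices. Terms divisible by $X^2$ cannot do so. By (2.1), the remaining factors are $dg_Z$, $A^\flat$, $dA^\flat$ and $F$, with all indices alternated, and the curvature of $g_Y$, with two indices alternated. The other curvature indices are contracted among themselves. By the Bianchi identity, this produces products of traces of powers of the curvature form [ABP, §2]. ∎

## 3. The local signature theorem

### 3.1. Characteristic forms near the boundary

The following lemma will rule out logarithmic divergences.

**Lemma 3.1.** *For a rigid metric, $L(g_Y)$ extends smoothly to the resolution of $Y$. So do controlled forms, and so does any smooth form that is associated with the family $\kappa$ over $Y$ and commutes with pull-back.*

*Proof.* Iterating Definition 1.1, we cover the resolution by charts $(y_0,x_1,y_1,\dots,x_l,y_l)$ in which
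$$g_Y=\kappa_0+\rho_1^2\Big(dx_1^2+x_1^2\big(\kappa_1+\rho_2^2(dx_2^2+x_2^2(\kappa_2+\cdots))\big)\Big).$$
Here $\kappa_m$ and $\rho_{m+1}$ involve only $y_0,\dots,y_m$. The family $\kappa$ is pulled back from the $y$ variables, and controlled forms are smooth in these charts. This proves the second assertion.

Choose an orthonormal coframe $e^i=w_i\theta^i$ adapted to the displayed sum. The $\theta^i$ form a smooth coframe up to the boundary, and $w_i$ is the product of the $x_m$ in front of the term in question. The form $d\theta^i$ involves only those $\theta^j$ that come from the same or earlier terms. For these, $w_i/w_j$ is smooth. Now
$$de^i=d\log w_i\wedge e^i+\sum\frac{w_i}{w_jw_k}\gamma^i_{jk}\,e^j\wedge e^k,\qquad\gamma^i_{jk}\text{ smooth}.$$
By Koszul's formula, the sum contributes to the connection forms smooth multiples of $(w_i^2/w_jw_k)\theta^i$, $(w_i/w_k)\theta^j$ and $(w_i/w_j)\theta^k$. A term $x_m^{-1}dx_m\wedge e^i$ contributes a smooth multiple of $w_i(x_1\cdots x_m)^{-1}\theta^i$. All of these are smooth, and hence so is the curvature. ∎

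### 3.2. Arbitrary depth

We now construct the eta forms and prove the limit formula together, by induction on the depth. Write $\Lambda(f)$ for the right side of the limit formula in Theorem 1.

**Proposition 3.2.** *To every rigid family of links $\kappa$ over a manifold $P$, with a self-dual mezzoperversity on its cones, one can associate a smooth form $\eta(\kappa)$ on $P$. It commutes with pull-back, and has the following property. Let $(g,a,f)$ be a smooth family of data, rigid and controlled near a compact set containing the supports of $f$. Then*
$$\mu_t(g,a;f)=\Lambda(f)+O(t^{1/2}),$$
*locally uniformly in the parameters and with all derivatives in them. In depth zero the error is $O(t)$.*

The form $\eta$ changes sign with the orientation of the link, so $\Lambda$ is defined even if $Y$ is not orientable.

*Proof.* By a partition of unity and induction, we may assume that $f=f_0(y)\chi(x/r_0)$ in a distinguished neighborhood. Here $\chi$ is a cutoff equal to one near zero, and $r_0$ is as small as we please.

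*Step 1: existence of the limit.* Put $\beta=-x\chi'$, so that
$$\chi(x/r_0)=\chi(x/t)+\int_t^{r_0}\beta(x/r)\frac{dr}{r}.\tag{3.1}$$
Fix $\psi\in C_c^\infty(\mathbb R^h)$ with integral one. We insert the identity $1=r^{-h}\int\psi((y-y_0)/r)\,dy_0$ in each term. With $r=t$, Proposition 2.1 gives
$$\mu_t\big(f_0\chi(x/t)\big)=\int f_0(y_0)\,m(y_0;\chi)\,dy_0+O(t).$$
In depth zero this is the only term.

For the other terms, $\mu_t(f_0\beta(x/r))=J(r,t/r)$, where
$$J(r,u)=\int r^{-h}\,\mu_u\big(g^r,a^r;\ f_0(y_0+ry)\psi(y)\beta(x)\big)\,dy_0 .$$
The test function is controlled, and its support meets only strata of smaller depth. Apply the inductive hypothesis with $(y_0,r)$ among the parameters. The supertrace converges as $u\to0$, with error $O(u^{1/2})$ in every derivative.

By Proposition 2.1, the supertrace vanishes to order $h$ at $r=0$ for each $u>0$. So does its limit. We can therefore divide by $r^h$ without losing the estimate. Thus $J$ is smooth in $r\in[0,r_0]$, and $J(r,u)=J(r,0)+O(u^{1/2})$ with all derivatives in $r$ and in the parameters.

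By Lemma 3.1, $J(r,0)=\Lambda(f_0\beta(x/r))=O(r)$. Hence $J(0,0)=0$, and
$$J(r,u)=J(r,0)+J(0,u)+O(ru^{1/2}),\qquad J(0,u)=O(u^{1/2}).$$
Integration gives
$$\int_t^{r_0}J(r,t/r)\frac{dr}r=\int_0^{r_0}J(r,0)\frac{dr}r+\int_0^1J(0,u)\frac{du}u+O(t^{1/2}).$$
The first integral on the right is the contribution to $\Lambda(f)$ of the strata other than $Y$.

By scaling, $J(0,u)=\int f_0\,m(y_0;\beta(u\,\cdot))\,dy_0$. Also $\chi(x)+\int_{1/R}^1\beta(ux)\,du/u=\chi(x/R)$. So the rest of the limit is
$$\int f_0(y_0)\lim_{R\to\infty}m\big(y_0;\chi(\cdot/R)\big)\,dy_0.\tag{3.2}$$
The limit in $R$ exists with all derivatives. Indeed, our estimates hold before integration in $y_0$, and $J(0,0)=0$ for every $f_0$. By Lemma 1.3 the result is independent of $\varphi$, and it is also the limit of the heat supertrace.

*Step 2: definition of $\eta$.* Consider a family $\kappa$ over an open set in $\mathbb R^j$, with $j+\dim C(Z)$ even. Take $g_Y$ Euclidean, $\rho=1$ and no twisting, and set
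$$\eta_j(\kappa)=\lim_{R\to\infty}m\big(\,\cdot\,;\chi(\cdot/R)\big)\,dy^1\cdots dy^j.\tag{3.3}$$
For the other parity set $\eta_j=0$. By Proposition 2.1, this is a limit of wedge polynomials. It therefore defines a smooth $j$-form over any $P$, compatible with pull-back. It is independent of the trivialization of the link bundle, because on each $j$-dimensional submanifold it is the part of an intrinsically defined measure carried by a stratum. Let $\eta=\sum\eta_j$. In depth zero, $\eta=1$.

*Step 3: identification of (3.2).* Write $\Theta_I^R$ for the wedge polynomials belonging to $\chi(\cdot/R)$. Fix an even $b\le h$ and put $j=h-b$. Take as base the product of a closed $b$-manifold $N$ with a flat piece of $\mathbb R^j$. Pull the connection $a$ back from $N$, and $\kappa$ back from $\mathbb R^j$, and take $\rho=1$. Only the terms with $\deg P_I=b$ survive.

By (d), the heat supertrace is a product. The factor from $N$ is computed by the classical local signature theorem [ABP]. Comparing the parts of the limit carried by the deepest stratum, we get
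$$\lim_{R\to\infty}\sum_{\deg P_I=b}P_I\wedge\Theta_I^R=\big(L\wedge\operatorname{ch}_2(E)\big)_{[b]}\wedge\eta_j .$$
The $P_I$ of degree $b$ are linearly independent as functions of curvature data in dimension $b$. One sees this on products of complex projective spaces and tori, with $F$ prescribed at a point. Hence $\Theta_I^R\to\ell_I\eta_j$ on $\mathbb R^j$, where $\ell_I$ is the coefficient of $P_I$ in $L\wedge\operatorname{ch}_2$.

A $j$-form is determined by its restrictions to $j$-planes, so the same limit holds over any base. The factor $\rho(y_0)$ only rescales $R$. Thus (3.2) equals $\int_Y f\,L(g_Y)\wedge\eta(\kappa)\wedge\operatorname{ch}_2(E)$. ∎

### 3.3. The index and the $L$-class

Proposition 3.2 and Lemma 1.3 give the limit formula of Theorem 1, and Lemma 3.1 gives the smoothness of the integrands. For a controlled form $\alpha$ set
$$\mathcal L(\alpha)=\sum_Y\int_Y\alpha\wedge L(g_Y)\wedge\eta_Y .$$
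By parity, $\mathcal L$ vanishes on forms of odd degree. Taking $f=1$ gives
$$\operatorname{ind}D=\mathcal L(\operatorname{ch}_2(E)).\tag{3.4}$$

Apply (3.4) to the trivial line bundle with connection $d+sa$. The index is independent of $s$, so $\mathcal L((da)^l)=0$ for $l\ge1$. By polarization, $\mathcal L(d(a_1\,da_2\cdots da_l))=0$ for controlled one-forms $a_i$. A partition of unity writes every controlled form of odd degree as a sum of forms $a_1\,da_2\cdots da_l$. So $\mathcal L$ is closed.

The classes $\operatorname{ch}_2(E)$ span the even cohomology. Hence (3.4) identifies $[\mathcal L]$ with the class dual to the twisted signatures, which is the homology $L$-class [ALMP3]. This proves Theorem 1, except for formula (4.1). If $\hat X$ has odd dimension, we apply the result to $\hat X\times S^1$ and obtain the same formula for its $L$-class.

## 4. The eta forms

We now evaluate (3.3) in terms of operators on a single cone $C=C(Z)$, with metric $g_C=dx^2+x^2g_Z$.

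Let $e_\alpha=\partial_\alpha-A_\alpha$ be the horizontal lifts, and define
$$\omega_\alpha=*_C^{-1}(\mathrm{Lie}_{e_\alpha}*_C),\qquad T_{\alpha\beta}=-[e_\alpha,e_\beta].$$
Put $\hat c(\xi)=\xi\wedge+\iota_\xi$ and
$$\mathbb X=d_C-\delta_C-\tfrac12\,dy^\alpha\omega_\alpha+\tfrac18\,dy^\alpha dy^\beta\,\hat c(T_{\alpha\beta}).$$
For smooth compact fibres, $-\mathbb X^2$ is the curvature of the Bismut superconnection [BL, §III]. Since $\mathbb X$ is a nilpotent perturbation of order zero of $d_C-\delta_C$, it makes sense on our domains as well.

On compactly supported forms, $e^{s\mathbb X}$ is given by a finite Dyson series and has finite propagation speed. We define $\varphi(i\mathbb X)$, and in particular $e^{\mathbb X^2}$, by Fourier inversion. Let $\gamma$ be the product of the $c(e^i)$ over an oriented orthonormal coframe of $C$. For $B=\sum dy^IB_I$ put
$$\operatorname{Tr}_j(\chi,B)=\sum_{|I|=j}dy^I\operatorname{Tr}(\gamma\chi B_I),\qquad \epsilon_j=i^{(j+\dim C)/2}(-1)^{j(j-1)/2}.$$
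In these traces $B_I$ is compressed to the support of $\chi$. The base is oriented before the cone.

**Proposition 4.1.** *If $j+\dim C$ is even, then*
$$\eta_j=\epsilon_j\,\pi^{-j/2}\lim_{R\to\infty}\operatorname{Tr}_j\big(\chi(x/R),\,e^{\mathbb X^2}\big).\tag{4.1}$$

Thus $\eta$ is given by the cone construction of Bismut and Cheeger [BC2], here with singular links and ideal boundary conditions.

*Proof.* We compute at $0\in\mathbb R^j$. Trivializing by parallel transport along rays, we may assume $A(0)=0$. Let
$$\varphi^{(j)}(\lambda)=\pi^{-j}\int_{\mathbb R^j}\varphi\big(\sqrt{|\xi|^2+\lambda^2}\big)\,d\xi .$$
By the Paley–Wiener theorem, this function also has compactly supported Fourier transform. We claim that
$$m(0;\chi)\,dy^1\cdots dy^j=\epsilon_j\operatorname{Tr}_j\big(\chi,\varphi^{(j)}(i\mathbb X)\big).\tag{4.2}$$

By Proposition 2.1, the left side is a polynomial in $\dot g_\alpha=\partial_\alpha g_C(0)$ and $T_{\alpha\beta}(0)$. The index count in that proof did not use the homogeneity of these tensors on the cone. For any locally bounded $\dot g$ and $T$, the same polynomial is the coefficient of $r^j$ in $\mu_1(\psi\chi)$ for a submersion metric over flat $\mathbb R^j$. This metric has fibres $g_C+ry^\alpha\dot g_\alpha$ and connection form $\frac12r^2y^\alpha T_{\alpha\beta}\,dy^\beta$.

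Both sides of (4.2) are continuous under bounded almost everywhere convergence. For the right side, apply the proof of Lemma 1.2 to the nilpotent perturbation. So we may assume that $\dot g$ and $T$ are smooth and compactly supported in $C^{\rm reg}$. We also cut them off for large $y$.

Let $Q_r=d-\delta$ on the total space, so that $\varphi(D)=\varphi(iQ_r)$. Its domain is now that of the product operator, independently of $r$. Write $\epsilon^\alpha=dy^\alpha\wedge$, let $\iota^\alpha$ be its adjoint, and put $c^\alpha=\epsilon^\alpha-\iota^\alpha$ and $\hat c^\alpha=\epsilon^\alpha+\iota^\alpha$. The usual decomposition of $d$ on a fibration gives
$$Q_r=d_C-\delta_C+\hat c^\alpha\,\mathrm{Lie}_{e_\alpha}+r\,\iota^\alpha\omega_\alpha+\tfrac{r^2}2\big(\epsilon^\alpha\epsilon^\beta\,\iota_{T_{\alpha\beta}}+\iota^\alpha\iota^\beta\,T_{\alpha\beta}^\flat\wedge\big).$$
The coefficients depend smoothly on $r$. At $r=0$ they are those of the central fibre, and $e_\alpha=\partial_\alpha$.

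The $c^\alpha$ preserve the domain, and we filter operators by their degree in the $c^\alpha$. The coefficient of $r^p$ in $Q_r$ has degree at most $p$. The same is then true of its resolvents and of $\varphi(iQ_r)$.

We have $\tau=i^{(j+\dim C)/2}c^1\cdots c^j\gamma$, so the supertrace sees only terms of degree $j$. At order $r^j$ we may therefore keep only terms of top degree, and treat the $c^\alpha$ as the Grassmann variables $dy^\alpha$. This replaces $Q_r$ by $\hat c^\alpha\partial_\alpha+\mathbb X$.

The two summands anticommute. After Fourier transform in $y$, the square is $-|\xi|^2+\mathbb X^2$. The trace in $y$ gives $(2\pi)^{-j}\int d\xi$. The trace on $\Lambda^*\mathbb R^j$, with the reordering of the Clifford factors, gives $2^j\epsilon_j$. This proves (4.2).

Finally, write the Gaussian as $\sum\varphi_m(2^m\,\cdot)$, as in Lemma 1.3, and apply (4.2) to each term. Dilating the cone reduces each term to unit scale. The left side is then bounded by a fixed seminorm of $\varphi_m$, uniformly in $R$. For large dilated cutoffs this follows from (3.3) and Banach–Steinhaus, and for small ones from Lemma 1.2. Each term tends to $\varphi_m(0)\eta_j$. Since $\varphi^{(j)}(\lambda)=\pi^{-j/2}e^{-\lambda^2}$ for the Gaussian, summation gives (4.1). ∎

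## 5. Piecewise flat approximation

In this section $M$ is a manifold, and $d$ has its usual domain, which is invariant under bi-Lipschitz maps [Te]. The metric $g_K$ is a bounded metric, so §1 applies to it. The open star of a $j$-simplex $\sigma$ is isometric to an open subset of $\mathbb R^j\times C(\sigma)$.

Until the last paragraph we assume that $n=4k+2l$ is even. We need test objects $b$ of degree $q=0$ or $q=1$, that is, functions or one-forms. We put
$$\mu_t(g,a;b)=\operatorname{Tr}\big(\tau\,c(b)\,\varphi(tD)\big).$$
When $q=0$, $c(b)$ is multiplication by $b$. When $q=1$, $\varphi$ is odd, still with $\hat\varphi\in C_c^\infty$.

### 5.1. A vanishing lemma

**Lemma 5.1.** *Let $g_0$ be the product of the Euclidean metric on $\mathbb R^j$ with a bounded metric on $\mathbb R^{n-j}$. If $2m+q<j$, the derivative of order $m$ of $\mu_1(g,a;b)$ in $(g,a)$ vanishes at $(g_0,0)$, for all bounded compactly supported $b$.*

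*Proof.* By multilinearity and the last assertion of Lemma 1.2, it suffices to consider special perturbations. The $i$-th one is $e^{ip_i\cdot y}$ times a $y$-independent tensor that involves $dy$ only through a single covector $v_i\cdot dy$. Similarly we may take $b=\psi(y)b_0$, where $b_0$ is independent of $y$ and involves at most $q$ such covectors.

By translation invariance, the derivative is a constant times $\int\psi(y)e^{i(\sum p_i)\cdot y}\,dy$. The vectors that occur number at most $2m+q$, so they lie in a hyperplane. Reflection in this hyperplane preserves the perturbations, $b_0$ and the integral, and it reverses the orientation. So the constant is zero. ∎

The case $m=q=0$ shows that on the cone $C(\sigma)$ the measure $\mu_t$ is supported within $O(t)$ of the vertex. Its mass is independent of $t$ by scaling. By Lemma 1.3 this mass is $\mathsf c(\sigma)$.

### 5.2. Comparison at the scale of the mesh

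Fix a smooth imaginary one-form $a$, with $F=da$. Let $\nu_t(g';b)$ be the coefficient of $s^l$ in the Taylor series of $\mu_t(g',sa;b)$.

Suppose that $g'$ is measurable, $|g'-g|\le C_0\varepsilon^2$ and $t\le\varepsilon$. Take normal coordinates at a point and rescale by $t$. On bounded sets the metric is Euclidean up to $O(\varepsilon^2)$, and in the radial gauge the connection is $O(t^2)$. By Lemma 5.1 with $j=n$, any term of order $l$ in the connection vanishes to order $2k$ in the metric. Taylor's theorem and Lemma 1.2 give
$$|\nu_t(g';b)|\le C\varepsilon^{4k}t^{2l}\|b\|_\infty\tag{5.1}$$
for $b$ supported in a ball of radius $O(t)$. The same bound holds in multilinear form, for $l$ different bounded connections.

Now partition $M$ into $O(t^{-n})$ measurable sets of diameter at most $t$. Replace $g$ by $g_K$ on one set at a time. Each replacement changes $\nu_t$ by a measure supported in a ball of radius $O(t)$. This measure has total mass zero, because the index does not change. Its total variation is $O(\varepsilon^{4k}t^{2l})$, by (5.1). Therefore
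$$|\nu_t(g_K;f)-\nu_t(g;f)|\le C\,t^{-n}\varepsilon^{4k}t^{2l+1}\|f\|_{C^1}.$$
Take $t=c_1\varepsilon$, where $c_1$ is a small constant fixed below. Proposition 3.2 in depth zero then gives
$$\nu_{c_1\varepsilon}(g_K;f)=\int_Mf\,L_k(g)\wedge\frac{(iF/\pi)^l}{l!}+O(\varepsilon\|f\|_{C^1}).\tag{5.2}$$

### 5.3. Below the scale of the mesh

**Lemma 5.2.** *Let $b$ be smooth of degree $q$. There is a number $E_q(b)$, independent of $t$, such that for $t\le c_1\varepsilon$*
$$t^q\,\nu_t(g_K;b)=E_q(b)+O\big(t\,\varepsilon^{q-1}\|b\|_{C^1}\big).$$
*Moreover $|\mathsf c(\sigma)|\le C\varepsilon^{4k}$ for $\dim\sigma=2l$, and*
$$E_0(f)=\sum_{\dim\sigma=2l}\mathsf c(\sigma)\int_\sigma f\,\frac{(iF/\pi)^l}{l!}.$$

*Proof.* Put $j=2l+q$. Barycentric coordinates are $O(1/\varepsilon)$-Lipschitz. Given a point, consider the simplex spanned by the vertices whose coordinates there exceed $C_1t/\varepsilon$. We choose $C_1$ large and then $c_1$ small. The point is then within $O(t)$ of this simplex, and its region of dependence lies in the open star. If the simplex has dimension greater than $j$, then $\nu_t$ vanishes near the point by Lemma 5.1. So $\nu_t$ is supported within $O(t)$ of the $j$-skeleton.

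An $O(t)$-neighborhood of the $(j-1)$-skeleton is covered by $O(\varepsilon^{-n}(\varepsilon/t)^{j-1})$ balls of radius $t$. By (5.1), it contributes $O(t\varepsilon^{q-1})$ to $t^q\nu_t$. Outside a sufficiently large such neighborhood, the support lies in disjoint tubes about the $j$-simplices. We cut these into blocks over cubes of side $t$. There are $O(\varepsilon^{-n}(\varepsilon/t)^j)$ blocks.

Consider a block centered at $p\in\sigma$. On each $n$-simplex containing $\sigma$, freeze $F$ and $b$ at $p$, in affine coordinates. By the bound on second derivatives, this changes them by $O(t)$. In the radial gauge about $p$, the rescaled connection changes by $O(t^3)$. By the multilinear form of (5.1), the block contributes
$$t^{2l}B_\sigma(p)+O(\varepsilon^{4k}t^{2l+1}).$$
Here $B_\sigma(p)$ is the contribution at $t=1$, per unit volume of $\mathbb R^j$, of the frozen data on $\mathbb R^j\times C(\sigma)$. This is well defined, because these data are translation invariant up to Lipschitz gauge transformations. By (5.1), both $B_\sigma$ and its Lipschitz constant are $O(\varepsilon^{4k})$. Summation proves the first assertion, with $E_q=\sum_\sigma\int_\sigma B_\sigma$.

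It remains to compute $B_\sigma$ when $q=0$. We may test against a radial function of $y$. In the radial gauge, the components of $F$ tangent to $\sigma$ give terms with two $\mathbb R^{2l}$-indices, and the other components give terms with at most one. A product of $l$ terms with fewer than $2l$ such indices vanishes, by a coordinate reflection. So only the tangential part $F'$ matters.

Suppose $F'$ is the constant curvature of a line bundle on a large flat torus $T^{2l}$. On $T^{2l}\times C(\sigma)$ we have $D^2=D_1^2+D_2^2$ and $\tau=\tau_1\tau_2$. The nonzero eigenvalues of $D_1^2$ cancel in pairs, so the total mass is $\operatorname{ind}(D_1)\,\mathsf c(\sigma)$. Also $\operatorname{ind}D_1=\int_{T^{2l}}(iF'/\pi)^l/l!$. Such $F'$ are dense. Hence
$$B_\sigma\,d\mathrm{vol}_\sigma=\mathsf c(\sigma)\,f\,(iF'/\pi)^l/l!$$
for every $F'$. This gives the formula for $E_0$. The bound on $B_\sigma$ gives the bound on $\mathsf c(\sigma)$. ∎

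*Proof of Theorem 2.* Write $\varphi(\lambda)-\varphi(\lambda/2)=\lambda\varphi_1(\lambda)$. The function $\varphi_1$ is odd and has compactly supported Fourier transform. Since $D$ anticommutes with $\tau$, cyclicity of the trace gives
$$\operatorname{Tr}\big(\tau fD\varphi_1(tD)\big)=-\tfrac12\operatorname{Tr}\big(\tau c(df)\varphi_1(tD)\big).$$
By Lemma 5.2, applied to $\varphi_1$ with $q=1$,
$$\nu_t(g_K;f)-\nu_{t/2}(g_K;f)=-\tfrac12E_1(df)+O(t\|f\|_{C^2}).$$
The case $q=0$ shows that $\nu_t(g_K;f)\to E_0(f)$ as $t\to0$, with $K$ fixed. Hence $E_1(df)=0$. Summing over $t=2^{-m}c_1\varepsilon$, we obtain
$$\nu_{c_1\varepsilon}(g_K;f)=E_0(f)+O(\varepsilon\|f\|_{C^2}).$$

Together with (5.2), this proves the theorem for $\alpha=f\,(i\,da/\pi)^l/l!$. By a partition of unity and polarization, every $2l$-form is a sum of such forms. The one-forms $a$ can be taken from a fixed finite list, with $\|f\|_{C^2}\le C\|\alpha\|_{C^2}$.

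If $n$ is odd, apply the result to $M\times S^1$. Divide the circle into intervals of length comparable to $\varepsilon$, and triangulate the prisms in the standard way. Consider a simplex of codimension $4k$. If it lies in $\sigma\times S^1$, with $\sigma$ of codimension $4k$ in $K$, its coefficient is $\mathsf c(\sigma)$. Otherwise its normal cone splits off a line, and its coefficient is zero by Lemma 5.1. Testing against the product of $\alpha$ with the volume form of the circle completes the proof. ∎
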